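\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Passive scalar turbulence in the autonomous Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Batchelor's law for a system that has neither randomness nor imposed time dependence. A scalar with a steady source is advected by the Navier--Stokes equations on $\T^2$ with a steady force. For every viscosity and every non-zero smooth source we find an open set of forces and an open set of initial velocities such that, along almost every individual solution, three laws hold in time average, uniformly for small diffusivity $\kappa$. The scalar dissipation rate is bounded away from zero and infinity. The variance flux is constant across scales. Every dyadic shell between a fixed wavenumber and $c\kappa^{-1/2}$ carries variance of order one. The last two laws also hold for $\kappa=0$. The proof uses a form of negative regularity mixing in which the fluid's own instability takes the place of noise.
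\end{abstract}

\section{Introduction}

We study the autonomous system on $\T^2=\R^2/2\pi\Z^2$
\begin{align}
\partial_tu+u\cdot\nabla u+\nabla p&=\nu\Delta u+F(x),\qquad \operatorname{div}u=0,\label{NS}\\
\partial_tg+u\cdot\nabla g&=\kappa\Delta g+b(x),\qquad g|_{t=0}=0,\label{AD}
\end{align}
where the force $F$ and the source $b$ have mean zero. Batchelor \cite{Bat} predicted that, for small $\kappa$, the variance supplied by $b$ travels at a constant rate to wavenumbers of order $\kappa^{-1/2}$. He also predicted that each dyadic shell on the way holds about the same amount of variance. This is the $k^{-1}$ law of passive scalar turbulence.

The rigorous theory rests on noise. Bedrossian, Blumenthal and Punshon-Smith proved Lagrangian chaos and exponential mixing for white-in-time forces \cite{BBPS1,BBPS2}. With a white-in-time source, they deduced the cumulative law $\E\sum_{|k|\le N}|\hat g_k|^2\asymp\log N$ \cite{BBPS3}. Cooperman and Rowan \cite{CR} added lower bounds on annuli. Bedrossian, Flynn and Punshon-Smith \cite{BFPS} showed that suitable random flows contract $H^{-\delta}$ in expectation, and deduced that there is a unique ``ideal'' turbulent state at $\kappa=0$. See also \cite{DD}, and \cite{ACF} for the stability of this contraction.

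Noise plays two separate roles in these works. It makes the velocity mixing, and it makes the variance input a known positive constant, by It\^o's formula. With a deterministic source the input is $\langle g,b\rangle$, and mixing does not prevent its average from vanishing. Liss and Mattingly \cite{LM} overcame this for a prescribed Lipschitz, time-periodic sawtooth flow. They proved the cumulative law at $\kappa=0$ for pulsed sources and for a class of time-periodic ones, and they left $\kappa>0$ open.

Here we remove both kinds of noise and all imposed time dependence. We also obtain two-sided bounds on each dyadic shell, along individual solutions.

\subsection{Statement of the main result}

Write $e_k=e^{ik\cdot x}$ and $\|f\|_r^2=\sum_k|k|^{2r}|\hat f_k|^2$ for mean-zero $f$. Let $\|f\|=\|f\|_0$, with inner product $\langle\cdot,\cdot\rangle$. Let $P_N$ be the projection onto $N\le|k|<2N$. Let $m_N$ be the continuous radial multiplier that equals $1$ for $|k|\le4N/3$, equals $0$ for $|k|\ge5N/3$, and is affine in $|k|$ in between. The variance flux through wavenumber $N$ is
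\[
\Pi_N=\langle u\cdot\nabla g,m_Ng\rangle .
\]
For a function $\varphi(t)$, we write $c\le\overline\varphi\le C$ if all limit points of $t^{-1}\int_0^t\varphi$, as $t\to\infty$, lie in $[c,C]$.

\begin{theorem}\label{main}
Let $\nu>0$, and let $b\ne0$ be smooth with mean zero. There exist a smooth force $F_0$, a neighborhood $\mathcal F$ of $F_0$ among mean-zero forces in $H^7$, a non-empty open set $\mathcal U$ of divergence-free $H^7$ fields, a smooth divergence-free field $e$, and constants $c,C,N_0,\kappa_0>0$ with the following property.

Let $F\in\mathcal F$, $u_0\in\mathcal U$ and $\kappa\in[0,\kappa_0]$. For almost every $a\in[-1,1]$, the solution of \eqref{NS}--\eqref{AD} with $u|_{t=0}=u_0+ae$ satisfies:
\begin{enumerate}
\item[(i)] \emph{(Anomalous dissipation.)} $c\le\overline{\langle g,b\rangle}\le C$. If $\kappa>0$, then also $c\le\overline{\kappa\|\nabla g\|^2}\le C$.
\item[(ii)] \emph{(Constant flux.)} For all integers $1\le N\le\kappa^{-1/2}$,
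\[
-C(N^{-1}+\kappa N^2)\le\overline{\Pi_N-\langle g,b\rangle}\le C(N^{-1}+\kappa N^2).
\]
\item[(iii)] \emph{(Batchelor's law.)} For all integers $N_0\le N\le c\kappa^{-1/2}$,
\[
c\le\overline{\|P_Ng\|^2}\le C .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $\kappa=0$ there is no upper limit on $N$. The time-averaged variance below wavenumber $N$ then grows like $\log N$, and the flux to infinity is positive. This is a deterministic version of the ideal turbulence of \cite{BFPS}.
\end{remark}

\begin{remark}
The force is constructed, and the data in $\mathcal U$ have a large mean velocity, which \eqref{NS} conserves. We make no claim about arbitrary forces or about initial velocities outside $\mathcal U$. The exceptional set of $a$ may depend on $\kappa$. As in \cite{BBPS3}, the Reynolds number is fixed.
\end{remark}

\subsection{Comments on the proof}

In Section~\ref{sec:force} we show that \eqref{NS} can imitate any finite-dimensional system with a circle symmetry, together with a prescribed Lagrangian flow. A fast mean flow sweeps perturbations through a steady pattern, and averaging produces a linear operator that we can program. The strategy of realizing vector fields by singular perturbation is taken from Vakulenko \cite{Vak}, and the use of triads as gates from Tao \cite{Tao}. Related universality results for the Euler equations appear in \cite{TdL}, and chaotic solutions for Kolmogorov forcing in \cite{NSc}.

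In Section~\ref{sec:mix} we imitate a system that multiplies an angle by a large integer in each cycle, much like Kuznetsov's oscillators \cite{Kuz}. The angle sets the phases of two shears, as in Pierrehumbert's model \cite{BCZG}. We follow short curves of initial data, in the manner of standard pairs \cite{Dol}. Along such a curve the past flow maps differ only by diffeomorphisms close to the identity. A contraction of $H^{-\delta}$, of the type found in \cite{BFPS} and perturbed in \cite{ACF}, can therefore be iterated without independence.

Section~\ref{sec:spec} proves the three laws. The input is positive because the fluid simply translates for most of each cycle. For the upper bound on a single shell, we use the $K$-functional of the pair $(L^2,H^{-\delta})$. It turns conservation of $L^2$ and contraction of $H^{-\delta}$ into an inequality that telescopes. A law of large numbers then passes from averages over $a$ to individual solutions.

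\section{Constructing the force}\label{sec:force}

Choose a primitive frequency $\mathbf v$ such that $\hat b$ does not vanish identically on $\Z\mathbf v$. Rotate coordinates so that $\mathbf v$ is vertical. Complete it to a basis $(\mathbf h,\mathbf v)$ of the frequency lattice, where $\mathbf h$ has first coordinate $h>0$. We call $p\mathbf h+\Z\mathbf v$ \emph{column $p$}. The column $0$ part $b_0$ of $b$ is non-zero. Let $\mathbf e$ be the horizontal unit vector.

Write $u=\bar u+K\omega$, where $\bar u$ is the mean, $K=\nabla^\perp\Delta^{-1}$, and $\omega$ lies in the space $\cH$ of mean-zero $H^6$ functions. Put
\[
\nabla_W=KW\cdot\nabla,\qquad L_Wv=-\nabla_Wv-\nabla_vW,\qquad L_l=L_{e_l}.
\]
Then
\[
L_le_k=\gamma(l,k)e_{k+l},\qquad \gamma(l,k)=(l\wedge k)(|k|^{-2}-|l|^{-2}),
\]
where $\gamma(l,k)=0$ for parallel vectors.

\begin{proposition}\label{real}
There are non-parallel frequencies $k_1,k_2$ with the following property. Let $V:\C^d\to\C^d$ and $o_1,o_2:\C^d\to\C$ be smooth and compactly supported, and let them commute with multiplication by unit complex numbers. Let $\Xi_\tau$ be the flow of $V$. Let $\Phi_\tau^Z$ be the flow on $\T^2$ of the velocity
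\[
K\sum_{i=1,2}\big(o_i(\Xi_\tau Z)e_{k_i}+\mathrm{c.c.}\big).
\]
Given $r_0,\eta>0$, there exist a smooth force $F_0$, numbers $c_*,T>0$, a Hilbert space $\mathcal Y$, and affine coordinates $(Z,y)\in\C^d\times\mathcal Y$ on $\cH$ whose $Z$-directions are smooth functions, such that the following hold for $\bar u=c_*\mathbf e$, $|Z|\le r_0$ and $\|y\|\le1$.
\begin{enumerate}
\item[(a)] For $\tau\in[\frac12,2]$, the time $\tau T$ map of \eqref{NS} is $\eta$-close in $C^2$ to $(Z,y)\mapsto(e^{-ihc_*\tau T}\Xi_\tau Z,0)$.
\item[(b)] For $\tau\in[0,2]$, the Lagrangian map at time $\tau T$, minus $c_*\tau T\mathbf e$, is $\eta$-close to $\Phi^Z_\tau$ in $C^3(\T^2)$. The same holds for their first derivatives in $(Z,y)$.
\end{enumerate}
\end{proposition}

\subsection{A programmable linear operator}

Let $W$ be smooth and real, with column components $W_p$ and $W_0=0$. Define a column $0$ vorticity $s(W)$ and an operator $\cA(W)$ by
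\[
\nabla_{s(W)}=-\sum_{p>0}\frac{i}{hp}[\nabla_{W_p},\nabla_{W_{-p}}],\qquad
\cA(W)=\sum_{p>0}\frac{i}{hp}[L_{W_p},L_{W_{-p}}]-L_{s(W)}.
\]
Fix a large integer $R\ge100$. The $i$-th \emph{block}, for $i\ge1$, consists of the five frequencies
\[
k^i_0=R^i\mathbf v,\qquad k_t^i=\mathbf h+tR^i\mathbf v\quad(t=2,3,5,6).
\]
We take $k_1=k^1_2$ and $k_2=k^2_2$.

\begin{lemma}\label{alg}
If $R$ is large enough, the following holds for every finite union $S$ of blocks. Prescribe complex numbers $c_{k'k}$ for all $k,k'\in S$ that lie in column $1$ and in different blocks. Then there are smooth $W^\Lambda$, $\Lambda\ge1$, with
\[
\cA(W^\Lambda)=i\Lambda D+\cA_1+\Lambda^{-1}\cA_2 .
\]
Here $D$ is a real odd Fourier multiplier, $\cA_1$ and $\cA_2$ have order at most one, and:
\begin{enumerate}
\item[(a)] $D=0$ on $\pm S$. The relations $D(k)=0$, $D(k)=D(k')$ with $k\neq k'$, and $D(k)+D(k')=D(k+k')$ with $k\wedge k'\ne0$ hold only when all the frequencies involved lie in $\pm S$.
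\item[(b)] $\cA_1$ has zero diagonal. Its only matrix entries between frequencies of $\pm S$ are the $c_{k'k}$ and the conjugate entries required by reality.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: diagonal terms.} Direct computation gives $[L_l,L_{-l}]e_k=d_l(k)e_k$, where
\[
d_l(k)=(l\wedge k)^2(|k|^{-2}-|l|^{-2})(|k+l|^{-2}-|k-l|^{-2}).
\]
This is odd in $k$ and jointly homogeneous of degree zero. Using $2|l\wedge k|\le|k+l||k-l|$ when $|k|\asymp|l|$, we get
\begin{equation}\label{dbound}
|d_l(k)|\le C\min(|k|/|l|,\,|l|/|k|).
\end{equation}

Regard $d_l(k)$ as a rational function of $l\in\C^2$, and let $\mathbf i=(1,i)$. It has a pole along the line $k+\C\mathbf i$, on which $|k-l|^2$ vanishes. If $k'\neq\pm k$ is real, $d_l(k')$ has no pole along that line. Hence the functions $l\mapsto d_l(k)$, for real $k\ne0$ distinct up to sign, are linearly independent.

\emph{Step 2: the multiplier.} By Step 1 there are $\lambda_1,\dots,\lambda_5\in\R^2$, with distinct positive first coordinates, such that the matrix $\mathsf M=(d_{\lambda_j}(t\mathbf v))$, $t\in\{1,2,3,5,6\}$, is invertible. Reflecting $\lambda_j$ in the horizontal axis changes the sign of $d_{\lambda_j}(t\mathbf v)$.

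For each block $i$ of $S$, choose frequencies $l^\pm_{ij}$ within bounded distance of $R^i\lambda_j$ and of its reflection. For large $R$ they can be taken in pairwise distinct positive columns. Add the \emph{far} frequencies $p\mathbf h+2^p\mathbf v$, for all $p$ beyond those columns. A non-zero rational function vanishes at only finitely many far frequencies.

Let $D=\sum_l\alpha_ld_l$, summed over all the chosen frequencies. Give the far frequencies independent weights $\alpha_l$, uniformly distributed in intervals $(0,\bar\alpha_l)$. Take the $\bar\alpha_l$ small and decreasing faster than every power of $|l|$. Give $l^\pm_{ij}$ the weight $1\pm x_{ij}$. By homogeneity and \eqref{dbound}, the linear system $D|_S=0$ reads, block by block,
\[
2\mathsf Mx_i=O(R^{-1})(1+\|x\|_\infty)+O\Big(\sum\bar\alpha_l\Big),
\]
uniformly in $S$. It has a solution with $\|x\|_\infty\le\frac12$, which is affine in the far weights. So all the weights are positive.

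Consider a relation in (a) that involves a frequency outside $\pm S$. After substituting for $x$, it is an affine equation in the far weights. The coefficient of $\alpha_l$ is a non-trivial combination of the functions $d_l(k)$, so it is non-zero for some far $l$. The relation therefore fails almost surely. There are countably many relations, so we can fix weights satisfying (a).

\emph{Step 3: off-diagonal terms.} Take $k,k'$ as in the statement, and put $n=k'-k$. By uniqueness of expansions in base $R$ with small digits, the only pairs in $\pm S$ that differ by $n$ are $(k,k')$ and $(-k',-k)$.

Let $C_{l,n}$ be $[L_{l+n},L_{-l}]$ minus the multiple of $L_n$ that has the same transport part. Then $C_{l,n}e_j=r_l(j)e_{j+n}$, where
\[
r_l(j)=\gamma(l+n,j-l)\gamma(-l,j)-\gamma(-l,j+l+n)\gamma(l+n,j)-\sigma_l\,\gamma(n,j),
\]
and $\sigma_l$ is rational with denominator $|l|^2|l+n|^2$. On the line $l=k+t\mathbf i$, the coefficients of the pole $|k-l|^{-2}$ in $r_l(k)$ and in $r_l(-k')$ are, respectively,
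\[
-t^2(k\wedge\mathbf i)(k'\wedge\mathbf i)\big(|k|^{-2}-|l|^{-2}\big),\qquad
t^2(k\wedge\mathbf i)(k'\wedge\mathbf i)\big(|k'|^{-2}-|l+n|^{-2}\big).
\]
These have poles at the distinct points $t=-\frac12k\cdot\bar{\mathbf i}$ and $t=-\frac12k'\cdot\bar{\mathbf i}$. So $r_l(k)$ and $r_l(-k')$ are linearly independent functions of $l$.

We can therefore assign to each unordered pair $\{k,k'\}$ two far frequencies $l$ and two numbers $\zeta_l$ such that $\sum_l(i\zeta_lC_{l,n}+\mathrm{c.c.})$ has the prescribed entries. We use different far frequencies for different pairs, and set $\zeta_l=0$ for all other $l$. Let $\cA_1$ be the sum of these operators.

Finally, if column $p>0$ contains a chosen frequency $l$, put
\[
W^\Lambda_p=\sqrt{hp\alpha_l\Lambda}\,e_l+\sqrt{hp/(\alpha_l\Lambda)}\,\zeta_le_{l+n}.
\]
Otherwise put $W_p^\Lambda=0$. Let $W^\Lambda_{-p}$ be the conjugate of $W_p^\Lambda$. Expanding $\cA(W^\Lambda)$ gives the result.
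\end{proof}

\subsection{Proof of Proposition \ref{real}}

We take three limits. The parameters are chosen in the reverse order: first $\eps$, then $\Lambda$, then $c_*$.

\medskip\noindent\emph{Step 1: $c_*\to\infty$.}
Put $\varrho=c_*^{-1/2}$ and $U=\varrho^{-1}W-s(W)$. Choose $F_0$ so that $c_*\mathbf e+KU$ is a steady solution of \eqref{NS}. In the frame of the mean flow, $v=\omega-U$ solves
\[
\partial_tv=\nu\Delta v-\nabla_vv+\varrho^{-1}G'(c_*t)v-L_{s(W)}v,\qquad G(r)=L_{\partial_1^{-1}W(\cdot+r\mathbf e)} .
\]
Substitute $v=e^{\varrho G(c_*t)}w$. The singular terms combine to
\[
\varrho^{-1}\Big(e^{-\varrho G}G'e^{\varrho G}-\int_0^1e^{-r\varrho G}G'e^{r\varrho G}\dd r\Big)=\tfrac12[G',G]+O(\varrho).
\]
The error has order one, because commutators of transport operators plus operators of order $-1$ are again of this form. Similarly, the Laplacian changes by $O(\varrho)$ in operators of order two. The time average of $\frac12[G',G]-L_{s(W)}$ is $\cA(W)$. By Lemma~\ref{avg}, the limit equation is
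\begin{equation}\label{eff}
\partial_tw=\nu\Delta w-\nabla_ww+\cA(W)w .
\end{equation}

Apply the same computation to the transport equation, with $-\nabla_W$ in place of $L_W$. It conjugates the Lagrangian flow by diffeomorphisms that tend to the identity. The averaged drift $Ks(W)$ is cancelled by the term $-s(W)$ in $U$. So the limiting Lagrangian velocity is $Kw$. In the original frame, $\omega=U+e^{\varrho G(0)}w$ is a fixed affine change of variables.

\medskip\noindent\emph{Step 2: $\Lambda\to\infty$.}
Take $W=W^\Lambda$ in \eqref{eff}, and conjugate by the isometry $e^{i\Lambda Dt}$, which fixes the modes in $\pm S$. By Lemma~\ref{avg}, only resonant terms survive. Lemma~\ref{alg} identifies them. The modes outside $\pm S$ solve the heat equation and do not contribute to the Lagrangian velocity. The modes in $S$ solve
\begin{equation}\label{gal}
\dot w_k=-\nu|k|^2w_k+\sum_{k'}c_{kk'}w_{k'}+(\text{Euler triads within }\pm S).
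\end{equation}
The only interacting triads are $k^i_2+k^i_0=k^i_3$ and $k^i_5+k^i_0=k^i_6$. The couplings $c_{kk'}$ are ours to choose.

\medskip\noindent\emph{Step 3: $\eps\to0$.}
On a ball containing the relevant trajectories, approximate $V,o_1,o_2$ by polynomials and average these over the circle action. We may then assume that they are combinations of monomials $Z^I\bar Z^J$ with $|I|=|J|+1$.

Rescale the modes of $S$ to variables $x_k$, and use the blocks as follows.

\emph{Gates.} In a gate block put
\[
(w_2,w_3,w_5,w_0,w_6)=(\eps^2x_2,\eps^2x_3,\eps^2x_5,\eps^4x_0,\eps^6x_6).
\]
Up to $O(\eps^4)$, the only remaining triad terms are $\gamma(k_3^i,-k_2^i)x_3\bar x_2$ in $\dot x_0$ and $\gamma(k^i_0,k^i_5)x_0x_5$ in $\dot x_6$. Both coefficients are non-zero. We use couplings to make $x_2,x_3,x_5$ relax to variables from other blocks. At equilibrium $x_6$ is a non-zero multiple of $x_3\bar x_2x_5$. A finite chain of gates thus computes every required monomial.

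\emph{Memory.} For each coordinate $Z_j$, take one column $1$ mode from each of two blocks. All modes in these blocks are scaled by $\eps^2$. Call the two modes $x,x'$, with viscous rates $\lambda,\lambda'$. Choose couplings so that, up to $O(\eps^2)$,
\[
\dot x=\lambda(x'-x)+\eps\frac{\lambda+\lambda'}{\lambda'}\ell_j,\qquad\dot x'=\lambda'(x-x').
\]
Here $\ell_j$ is the combination of gate outputs and primed memory modes that represents $V_j$. The gates read the primed modes. Define $Z_j=(\lambda'x+\lambda x')/(\lambda+\lambda')$. Then $\dot Z_j=\eps\ell_j+O(\eps^2)$, while $x-x'$ is damped.

\emph{Outputs.} In blocks $1$ and $2$, scale $w_{k_i}$ by $\eps$ and the other modes by $\eps^2$. The triad terms are then $O(\eps)$. Let $x_{k_i}$ relax to the combination that represents $o_i$.

Now let $x$ list all variables other than $Z$, with the differences of memory modes first. The system has the form
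\[
\dot Z=\eps\big(\ell(Z,x)+O(\eps)\big),\qquad \dot x_j=-\lambda_jx_j+f_j(Z,x_1,\dots,x_{j-1})+O(\eps),
\]
where $\lambda_j>0$, and the $f_j$ and the errors are polynomials. The fast equations at $\eps=0$ have a polynomial equilibrium $x_*(Z)$, and $\ell(Z,x_*(Z))=V(Z)$.

By induction on $j$, we have $x-x_*(Z)=O(\eps+e^{-ct})$ as long as $Z$ stays bounded. The differentiated equations are triangular in the same way, so this bound also holds for derivatives in the initial data. Take $T=1/\eps$. Gr\"onwall's inequality shows that the time $\tau T$ map tends to $(\Xi_\tau Z,x_*(\Xi_\tau Z))$ in $C^2$ on bounded sets, for $\tau\in[\frac12,2]$. In the time $\tau$, the Lagrangian velocity is that of the two output modes plus $O(\eps)$. This gives the convergence in (b).

Let $y$ consist of $x$ and the modes outside $\pm S$. Before letting $\eps\to0$, multiply the norm on $x$ by a constant so small that the limit $x_*(\Xi_\tau Z)$ is much smaller than $\eta$ in $C^2$. The modes outside $\pm S$ decay by a factor $e^{-\nu\tau T}$. Returning to the original frame multiplies $Z$ by $e^{-ihc_*\tau T}$ and acts isometrically on $y$. This proves the proposition. \qed

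\section{Low regularity mixing along curves of data}\label{sec:mix}

From now on $\delta=\frac18$. For an area-preserving diffeomorphism $\phi$, write $\phi_*f=f\circ\phi^{-1}$. Interpolation and duality give
\begin{equation}\label{lip}
\|\phi_*f\|_{\pm\delta}\le\|D\phi\|_\infty^\delta\|f\|_{\pm\delta}.
\end{equation}
Fix $\beta\in(0,10^{-2}]$ such that $\sqrt\beta\,\|b\|_\delta^2\le\|b_0\|^2/100$.

\subsection{Two shears}

Let
\[
\Sigma^i_\theta(x)=x+Ak_i^\perp\sin(k_i\cdot x+\theta),\qquad\psi_{\alpha,\theta}=\Sigma^2_{\alpha+q\theta}\circ\Sigma^1_{\alpha+\theta}.
\]

\begin{lemma}\label{shear}
There are $A$ and an integer $q$ such that, for all $\alpha$ and all mean-zero $f$,
\[
\avg_{\theta\in[0,2\pi]}\|(\psi_{\alpha,\theta})_*f\|_{-\delta}^2\le\frac\beta8\|f\|_{-\delta}^2 .
\]
\end{lemma}

\begin{proof}
First let the two phases be independent and uniform. By the Bessel expansion of $e^{is\sin\theta}$, the mean squares of the Fourier coefficients evolve by a Markov chain. Use the integer coordinates $j=(k_1\wedge k,k_2\wedge k)$, for which $|j|\asymp|k|$, and put $\Delta_0=k_2\wedge k_1$. The two steps of the chain are
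\[
j_2'=j_2+\Delta_0\,\xi(Aj_1),\qquad j_1'=j_1-\Delta_0\,\xi'(Aj_2'),
\]
where $\xi(s)$ and $\xi'(s)$ have the law $\PP(\xi(s)=n)=J_n(s)^2$.

The characteristic function of $\xi(s)$ is $J_0(2s\sin\frac t2)$, which is $O(|st|^{-1/2})$ for $|t|\le1$. By Esseen's concentration inequality, $\xi(s)$ lies in a given interval of length $r\ge1$ with probability at most $C(r/|s|)^{1/2}$. Hence
\[
\E\max(1,|n+\Delta_0\xi(s)|)^{-1/4}\le C|s|^{-1/4}
\]
uniformly in $n$. Also $|J_n(s)|\le(|s|/2)^{|n|}/|n|!$, so $\PP(|\xi(s)|\ge r)\le Ce^{-cr}$ for $r\ge5|s|$.

Use the concentration bounds when $|j_2|\le10|\Delta_0Aj_1|$, and the tail bound otherwise. This gives
\[
\E\max(1,|j_2'|)^{-1/4}\le C|j|^{-1/4},\qquad\PP(j_2'=0)\le CA^{-1/4}|j|^{-1/4}.
\]
When $j_2'\ne0$, the second step contributes $C|Aj_2'|^{-1/4}$. So $\E|j'|^{-1/4}\le CA^{-1/4}|j|^{-1/4}$. For large $A$ we obtain the claim for independent phases, with constant $\beta/16$.

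Now divide the circle into $q$ equal arcs. If $\theta,\theta'$ lie in the same arc and $q$ is large, then $\psi_{\alpha,\theta}=\phi\circ\Sigma^2_{\alpha+q\theta}\circ\Sigma^1_{\alpha+\theta'}$ with $\|D\phi\|_\infty\le2$. On each arc $q\theta$ is uniform on the circle. Apply \eqref{lip}, and average over $\theta$, $\theta'$ and the arcs.
\end{proof}

\subsection{The model and its cycles}

We choose the remaining constants in this order: a small $\iota$, a small $\eta_1$, a large integer $m$, a small $\eta$, and a large $\mu$. Constants written $C_A$ depend only on $A$ and $\beta$.

For $j=1,\dots,4$, let $\chi_j\ge0$ be a smooth function on $\R/\Z$ with integral one, supported in $(1-(6-j)\iota,\,1-(5-j)\iota)$. Let $G_j$ be smooth on $\C$, with $|G_j|\le1$ and $G_j(z)=(z/|z|)^j$ for $|z|\ge\frac12$. On $\C^4$ write
\[
Z=(\rho,\rho\sigma,\rho z,\rho z'),\qquad\alpha=\arg\rho,\qquad s=\frac{\arg\sigma}{2\pi},\qquad\theta=\arg z.
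\]
Consider
\begin{gather*}
\dot\rho=\mu(1-|\rho|)\rho,\qquad\dot\sigma=\big(2\pi i+\mu(1-|\sigma|)\big)\sigma,\\
\dot z'=\mu\chi_3(s)(G_m(z)-z'),\qquad\dot z=\mu\chi_4(s)(z'-z),\\
o_1=\tfrac12A|k_1|^2\chi_1(s)e^{i\alpha}G_1(z),\qquad o_2=\tfrac12A|k_2|^2\chi_2(s)e^{i\alpha}G_q(z).
\end{gather*}
Put $\mathbf p=(|\rho|,|\sigma|,|z|,z',y)$, and let $\mathcal D$ be the set where
\[
|\rho|,|\sigma|,|z|\in[\tfrac12,\tfrac32],\qquad|z'|\le2,\qquad|s|\le\iota/4,\qquad\|y\|\le1.
\]
Cut off the model, preserving its symmetry, away from the trajectories that start in $\mathcal D$.

During one turn of the clock $s$, the model first applies the shears $\psi_{\alpha,\theta}$. It then replaces both $z'$ and $z$ by $G_m(z)$, up to an error that tends to zero as $\mu\to\infty$.

Apply Proposition~\ref{real}. For $|\tau-1|\le\iota/4$, the time $\tau T$ map of \eqref{NS} is then $\eta$-close in $C^2(\mathcal D)$ to
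\begin{equation}\label{model}
(\theta,\alpha,s,\mathbf p)\mapsto\big(m\theta,\ \alpha-hc_*\tau T,\ s+\tau-1,\ (1,1,1,e^{im\theta},0)\big).
\end{equation}

For a continuous path $w$, let $X_{t,t'}$ be the flow of $\mathrm dX=u\dd t+\mathrm dw$. Call $w$ \emph{slow} if it oscillates by at most $\eta_2$ on every interval of length $2T$. Call the times in $[0,(1-6\iota)T]$ \emph{calm}. If $\eta_2$ is small enough, the following hold for slow paths, data in $\mathcal D$, and $0\le t\le t'\le\tau T$.
\begin{enumerate}
\item[(L1)] $\|DX_{t,t'}\|_\infty\le C_A$. The $C^1(\T^2)$ norms of $DX_{t,t'}$ and of the derivative of $X_{t,t'}$ in the data are at most $M=M(A,q,\iota)$.
\item[(L2)] In the frame moving with velocity $c_*\mathbf e$, the map $X_{t,t'}$ is $\eta$-close in $C^1$ to the identity if $t$ and $t'$ are calm. It is $\eta$-close to $\psi_{\alpha,\theta}$ if $t$ is calm and $t'=\tau T$.
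\end{enumerate}
These statements and \eqref{model} concern a bounded time interval and bounded data. They persist for $F$ in a neighborhood $\mathcal F$ of $F_0$ and for $\bar u$ near $c_*\mathbf e$.

Call a curve in $\mathcal D$ \emph{admissible} if it is a graph $\theta\mapsto(\alpha,s,\mathbf p)$ with $|\alpha'|,|s'|\le\eta_1$ and with all first and second derivatives bounded by $10$. Take such a curve of $\theta$-length at most $4\pi$. Put $\tau=1-s$, with $s$ evaluated at one of its points. By \eqref{model}, its image at time $\tau T$ is admissible, provided $\eta_1\le\iota/100$ and $\eta$ is small. The new angle $\Theta(\theta)$ satisfies $|\Theta'-m|\le1$ and $|\Theta''|\le1$.

Let $\mathcal U$ be a small neighborhood of the state $Z=(1,1,1,1)$, $y=0$, $\bar u=c_*\mathbf e$. Let $e$ be the velocity corresponding to the direction $(0,0,i/2,0)$. For $u_0\in\mathcal U$, the segment $\{u_0+ae:|a|\le1\}$ is admissible.

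Set $t_0=0$ and $\cP_0=\{[-1,1]\}$. Evolve the curve as above, cut its image into pieces of $\theta$-length between $2\pi$ and $4\pi$, and repeat. This gives nested partitions $\cP_n$ of $[-1,1]$ and times $t_n(a)$. Both $t_n$ and $t_{n+1}$ are constant on each $I\in\cP_n$, and $|t_{n+1}-t_n-T|\le\iota T/4$. We call $[t_n,t_{n+1}]$ \emph{cycle $n$}, and measure calm times from its start.

Let $\theta_n(a)$ be the angle at time $t_n$. Then $\theta_{n+1}'\ge(m-1)\theta_n'$. On $I\in\cP_n$ with $n\ge1$, the variation of $\theta_j$ is at most $4\pi(m-1)^{j-n}$ for $j\le n$. So for large $m$, the derivative $\theta_n'$ varies by a factor of at most $2$ on $I$. Consequently,
\begin{equation}\label{dens}
\text{if $a$ is uniform in $I$, the law of $\theta_n(a)\bmod2\pi$ is at most $4$ times the uniform law.}
\end{equation}
Finally, $u$ is bounded in $H^7$, uniformly in $a$ and $t$.

\subsection{Contraction without independence}

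Fix a slow path and an interval $I_0\in\cP_{n_0}$. From now on $s$ denotes a time. Fix $s$ in cycle $n_0$, and for $a\in I_0$ and $t_n\ge s$ put
\[
X_n=X_{s,t_n},\qquad\Phi_n=X_{t_n,t_{n+1}},\qquad Y_n=\partial_aX_n\circ X_n^{-1}.
\]
We have $Y_{n+1}=(\Phi_n)_*Y_n+\partial_a\Phi_n\circ\Phi_n^{-1}$. By (L1),
\[
\|Y_{n+1}\|_{C^1}\le M_1(\|Y_n\|_{C^1}+\theta_n'),
\]
where $M_1$ does not depend on $m$. For large $m$, induction gives
\begin{equation}\label{Y}
\|Y_n\|_{C^1}\le\frac{2M_1}{m-1}\,\theta_n'.
\end{equation}
For $a,a'$ in the same $I\in\cP_n$, the map $\phi_a=X_n(a)\circ X_n(a')^{-1}$ is obtained by flowing along $Y_n$ from $a'$ to $a$. By \eqref{Y}, it is within $CM_1/m$ of the identity in $C^1$.

\begin{lemma}\label{contr}
For $n\ge1$, $I\in\cP_n$, $a'\in I$ and every fixed mean-zero $f$,
\begin{equation}\label{step}
\avg_{a\in I}\|(\Phi_n(a)\circ\phi_a)_*f\|_{-\delta}^2\le\beta\|f\|_{-\delta}^2 .
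\end{equation}
Moreover, for $j\ge1$,
\begin{equation}\label{mix}
\avg_{a\in I_0}\|(X_{s,t_{n_0+j}})_*f\|_{-\delta}^2\le C_A\beta^j\|f\|_{-\delta}^2,
\end{equation}
and $C_A$ can be replaced by $1$ if $n_0\ge1$ and $s$ is calm.
\end{lemma}

\begin{proof}
On $I$ the angle $\alpha$ is within $4\pi\eta_1$ of a constant $\alpha_I$. By (L2),
\[
\Phi_n(a)\circ\phi_a=\phi'_a\circ\psi_{\alpha_I,\theta_n(a)}
\]
with $\|D\phi_a'\|_\infty\le2$, provided $\eta_1$, $M_1/m$ and $\eta$ are small in terms of $A$. Then \eqref{step} follows from \eqref{lip}, \eqref{dens} and Lemma~\ref{shear}.

Apply \eqref{step} to $X_n(a')_*f$, average over $a'\in I$, and sum over $I\subset I_0$. This shows that each complete cycle multiplies the left side of \eqref{mix} by at most $\beta$. The first, partial, cycle contributes at most $C_A$ by (L1). If $n_0\ge1$ and $s$ is calm, it contributes at most $\beta$, by the argument for \eqref{step} with $\phi_a=\mathrm{id}$.
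\end{proof}

\section{The scalar spectrum}\label{sec:spec}

Constants may now depend on everything fixed above, but not on $\kappa$, $N$, $F$ or $u_0$, unless stated otherwise. We write $\E_n$ for the conditional average over $a$ given $\cP_n$.

\subsection{Two reductions}

The solution operator of the advection--diffusion equation is $S_{s,t}=\E\,(X_{s,t})_*$, where $w=\sqrt{2\kappa}B$ and $B$ is a Brownian motion. Thus $g(t)=\int_0^tS_{s,t}b\dd s$.

Start $w$ at time $s$, and stop it when it first reaches the oscillation $\eta_2$ within a time span $2T$. The stopped path is slow. It differs from $w$ before time $t$ with probability at most $C(1+t-s)e^{-c/\kappa}$. Define $\tilde S_{s,t}$ by the same expectation, using the stopped path, when $t-s\le\kappa^{-2}$. Put $\tilde S_{s,t}=0$ otherwise. Since $\|S_{s,t}\|_{L^2\to L^2}\le e^{-\kappa(t-s)}$,
\begin{equation}\label{err}
\int_0^t\|S_{s,t}b-\tilde S_{s,t}b\|\dd s\le C\kappa .
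\end{equation}
For $\kappa=0$ we have $\tilde S=S$. By Jensen's inequality, \eqref{mix} applies to $\tilde S$.

The second reduction passes from averages over $a$ to individual solutions.

\begin{lemma}\label{lln}
Let $\xi_n=\sum_{j\ge0}\xi_{n,j}$ be functions of $a$. Suppose that $\|\xi_{n,j}\|_{L^2}\le Ce^{-cj}$, and that $\xi_{n,j}$ oscillates by at most $C^{j+1}2^{-r}$ on each interval of $\cP_{n+r}$ when $r>j$. The constants may depend on $\kappa$ and $N$. Then, for almost every $a$,
\[
\xi_n=o(n),\qquad\frac1n\sum_{i\le n}(\xi_i-\E_i\xi_i)\to0 .
\]
\end{lemma}

\begin{proof}
The first claim follows from $\sum n^{-2}\|\xi_n\|_{L^2}^2<\infty$. Splitting the sum over $j$ at a small multiple of $r$ gives $\|\xi_n-\E_{n+r}\xi_n\|_{L^2}\le C'e^{-c'r}$. Since $\xi_{n+r}-\E_{n+r}\xi_{n+r}$ is orthogonal to all $\cP_{n+r}$-measurable functions, the variables $\xi_n-\E_n\xi_n$ have exponentially decaying correlations. The strong law for weakly correlated variables \cite{Lyons} gives the second claim.
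\end{proof}

In our applications, $\xi_{n,j}$ is computed from the flow maps during cycles $n,\dots,n+j$, acting on the smooth function $b$. On an interval of $\cP_{n+r}$ the times of these cycles are constant, and $u(t_n)$ varies by $O((m-1)^{-r})$. The oscillation hypothesis then follows from Gr\"onwall's inequality.

As a first application, put
\[
\zeta_n=\sum_{j\ge0}2^j\int_{t_n}^{t_{n+1}}\sup_{t\in[t_{n+j},t_{n+j+1}],\ t\ge s}\|\tilde S_{s,t}b\|_{-\delta}^2\dd s .
\]
The $j$-th term is at most $C2^j$. By \eqref{mix} and (L1), its conditional average is at most $C(2\beta)^j$. So Lemma~\ref{lln} applies, and for almost every $a$
\begin{equation}\label{zeta}
\zeta_n=o(n),\qquad\limsup_{n\to\infty}\frac1n\sum_{i\le n}\zeta_i\le C.
\end{equation}
For $t$ in cycle $n$ and $0\le L\le n$, Cauchy--Schwarz and \eqref{err} give
\begin{equation}\label{old}
\Big(\int_0^{\min(t,\,t_{n-L+1})}\|S_{s,t}b\|_{-\delta}\dd s\Big)^2\le C\kappa^2+C\sum_{j=L}^n2^{-j/2}\zeta_{n-j}.
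\end{equation}
Taking $L=0$, we obtain
\begin{equation}\label{neg}
\overline{\|g\|_{-\delta}^2}\le C,\qquad\|g(t)\|_{-\delta}^2=o(t).
\end{equation}

\subsection{The input is positive}

\begin{lemma}\label{input}
For almost every $a$, we have $c\le\overline{\langle g,b\rangle}\le C$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{neg}. For the lower bound, put
\[
\xi_n=\int_{t_n}^{t_{n+1}}\int_s^\infty\langle\tilde S_{s,t}b,b\rangle\dd t\dd s .
\]
We estimate $\E_n\xi_n$, for $n\ge1$, in three parts. Let $T_c=(1-6\iota)T$.

First let $s$ and $t$ be calm times of the same cycle. By (L2), $\tilde S_{s,t}b$ differs from $b(\cdot-c_*(t-s)\mathbf e)$ by $O(\eta)$ in $L^2$. Horizontal translations fix $b_0$ and preserve its orthogonal complement. Therefore
\[
\iint_{0<s<t<T_c}\langle b(\cdot-c_*(t-s)\mathbf e),b\rangle\dd s\dd t=\frac12\Big\|\int_0^{T_c}b(\cdot-c_*s\mathbf e)\dd s\Big\|^2\ge\frac12T_c^2\|b_0\|^2 .
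\]

Next let $s$ be calm, and let $t$ be a calm time of cycle $n+j$ with $j\ge1$. By \eqref{mix}, (L2) and the choice of $\beta$, these times contribute at most
\[
T^2\sum_{j\ge1}2\beta^{j/2}\|b\|_\delta^2\le0.03\,T^2\|b_0\|^2
\]
in absolute value.

Finally, for each $j$, the pairs in which $s$ or $t$ is not calm have measure at most $15\iota T^2$. By \eqref{mix} and (L1), they contribute at most $C_A\iota T^2\|b\|_\delta^2$ in total.

We choose $\iota$ and $\eta$ so small that these three estimates give $\E_n\xi_n\ge T^2\|b_0\|^2/4$. This is consistent with our order of choices, because $C_A$ does not depend on $\iota$.

Lemma~\ref{lln} applies to $\xi_n$, split according to the cycle that contains $t$. For $t$ in cycle $n$, \eqref{err} and \eqref{zeta} give
\[
\int_0^t\langle g,b\rangle=\sum_{i<n}\xi_i+o(t)+O(\kappa t).
\]
The claim follows for small $\kappa_0$.
\end{proof}

\subsection{The upper bound on a shell}

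\begin{lemma}\label{upper}
For almost every $a$ and all integers $1\le N\le\kappa^{-1/2}$, we have $\overline{\|P_Ng\|^2}\le C$.
\end{lemma}

\begin{proof}
Let $\lambda=N^{2\delta}$ and $L=1+\lceil\log_2N\rceil$. We use the functional
\[
\cN_\lambda(f)=\min_{f=f_0+f_1}\big(\|f_0\|^2+\lambda\|f_1\|_{-\delta}^2\big)=\sum_k\frac{\lambda}{\lambda+|k|^{2\delta}}|\hat f_k|^2 .
\]
The minimizer satisfies $\|f_0\|_{-\delta}\le\|f\|_{-\delta}$. Also
\begin{equation}\label{tent}
(\cN_{2\lambda}-\cN_\lambda)(f)\asymp\sum_k\min\Big(\frac{|k|}N,\frac N{|k|}\Big)^{2\delta}|\hat f_k|^2 .
\end{equation}

\emph{Step 1: dependence on the data.} Fix $n\ge1$, an interval of $\cP_n$, and a slow path. Define $X_i$ and $Y_i$ with starting time $t_n$. Put
\[
g^w(t)=\int_{t_n}^t(X_{s,t})_*b\dd s,\qquad g_i=g^w(t_i).
\]
Then $g_{i+1}=(\Phi_i)_*g_i+b_i$, where $b_i$ is the contribution of cycle $i$. By (L1), $\|b_i\|_2\le C$ and $\|\partial_ab_i\|_1\le C\theta_i'$. By \eqref{mix}, $\E_n\|g_i\|_{-\delta}\le C$.

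The function $\dot g_i=(\partial_a+Y_i\cdot\nabla)g_i=(X_i)_*\partial_a(g_i\circ X_i)$ satisfies
\[
\dot g_{i+1}=(\Phi_i)_*\dot g_i+(\partial_a+Y_{i+1}\cdot\nabla)b_i .
\]
By \eqref{Y}, $\|\dot g_{i+1}\|_1\le C_A\|\dot g_i\|_1+C\theta_{i+1}'$. Since $m-1\ge2C_A$, we get $\|\dot g_i\|_1\le C\theta_i'$. Integrate this from $a'$ to $a$ within an interval $I\in\cP_i$. The result is
\begin{equation}\label{hol}
g_i(a)=(\phi_a)_*\big(g_i(a')+r_a\big),\qquad\|r_a\|_1\le C .
\end{equation}

\emph{Step 2: a telescoping inequality.} Let $g_i(a')=f_0+f_1$ be the minimizing decomposition for $\cN_\lambda$, and put $\Psi_a=\Phi_i(a)\circ\phi_a$. By \eqref{hol},
\[
g_{i+1}(a)=(\Psi_a)_*(f_0+r_a')+(\Psi_a)_*f_1,\qquad r_a'=r_a+b_i\circ\Psi_a,\qquad\|r_a'\|_1\le C .
\]
The map $(\Psi_a)_*$ preserves the $L^2$ norm exactly, and
\[
\|f_0+r_a'\|^2\le\|f_0\|^2+C\big(1+\|g_i(a')\|_{-\delta}\big).
\]
For the second piece we use \eqref{step} and $2\beta\le1$. Hence
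\[
\avg_{a\in I}\cN_{2\lambda}(g_{i+1}(a))\le\cN_\lambda(g_i(a'))+C\big(1+\|g_i(a')\|_{-\delta}\big).
\]
Averaging over $a'$ and $I$ gives $\E_n\cN_{2\lambda}(g_{i+1})\le\E_n\cN_\lambda(g_i)+C$. Since $g_n=0$, summation yields
\begin{equation}\label{tele}
\sum_{i=n+1}^{n+2L}\E_n(\cN_{2\lambda}-\cN_\lambda)(g_i)\le CL .
\end{equation}

For $t$ in cycle $i$, $g^w(t)$ differs from $(X_{t_i,t})_*g_i$ by $O(1)$ in $L^2$. Apply \eqref{lip} in $H^\delta$ to the frequencies of $g_i$ below $N$, and in $H^{-\delta}$ to the others. With \eqref{tent}, this gives
\[
\|P_Ng^w(t)\|^2\le C+C(\cN_{2\lambda}-\cN_\lambda)(g_i).
\]

\emph{Step 3: conclusion.} Put
\[
g^{(n)}(t)=\int_{t_n}^tS_{s,t}b\dd s,\qquad\xi_n=\int_{t_{n+L}}^{t_{n+2L}}\|P_Ng^{(n)}(t)\|^2\dd t .
\]
The function $g^{(n)}$ is the Brownian average of $g^w$. Paths that are stopped during these $2L$ cycles have probability at most $CLe^{-c/\kappa}$, and $\|g^w\|\le CL$ for every path. As $N\le\kappa^{-1/2}$, such paths contribute $O(1)$ to $\xi_n$. Jensen's inequality and \eqref{tele} give $\E_n\xi_n\le CL$. By Lemma~\ref{lln}, almost surely $\limsup n^{-1}\sum_{i\le n}\xi_i\le CL$.

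Apart from the first few, each cycle belongs to exactly $L$ of the intervals $[t_{n+L},t_{n+2L}]$. On such an interval, $g-g^{(n)}$ comes from sources more than $L$ cycles old. By \eqref{old} and \eqref{zeta},
\[
\overline{\|P_Ng\|^2}\le C+CN^{2\delta}\big(\kappa^2+2^{-L/2}\big)\le C. \qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $a$ for which \eqref{neg} and Lemmas~\ref{input} and~\ref{upper} hold.

If $\kappa>0$, then $g$ is bounded in $L^2$ and $\frac12\frac{\mathrm d}{\mathrm dt}\|g\|^2=\langle g,b\rangle-\kappa\|\nabla g\|^2$. So (i) follows from Lemma~\ref{input}.

Next,
\[
\frac12\frac{\mathrm d}{\mathrm dt}\langle m_Ng,g\rangle=-\Pi_N-\kappa\sum_km_N(k)|k|^2|\hat g_k|^2+\langle g,m_Nb\rangle .
\]
By \eqref{neg}, the time average of the left side tends to zero. By Lemma~\ref{upper} and a geometric sum over shells, the diffusive term has time average $O(\kappa N^2)$. Also $|\langle g,b-m_Nb\rangle|\le CN^{-1}\|g\|_{-\delta}$. This proves (ii).

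The upper bound in (iii) is Lemma~\ref{upper}. For the lower bound, put $l=k-k'$. Incompressibility gives $\hat u_l\cdot k=\hat u_l\cdot k'$, and so
\[
|\Pi_N|\le\sum_{k,k'}|m_N(k)-m_N(k')|\min(|k|,|k'|)\,|\hat u_l|\,|\hat g_k|\,|\hat g_{k'}| .
\]
A term vanishes unless $\min(|k|,|k'|)<5N/3$ and $\max(|k|,|k'|)>4N/3$. In a non-zero term, the product of the first two factors is at most $5|l|$.

If $|l|\le N/3$, both $k$ and $k'$ lie in the shell $N\le|\cdot|<2N$. If $|l|>N/3$, both have length at most $6|l|$. Young's inequality and the uniform $H^7$ bound on $u$ now give
\[
|\Pi_N|\le C\|P_Ng\|^2+C\sum_{|l|>N/3}|l|^{1+2\delta}|\hat u_l|\,\|g\|_{-\delta}^2\le C\|P_Ng\|^2+CN^{-1}\|g\|_{-\delta}^2 .
\]
By (i) and (ii), the time average of $\Pi_N$ is bounded below when $N$ is large and $\kappa N^2$ is small. Together with \eqref{neg}, this gives the lower bound in (iii).
\end{proof}

\appendix
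\section{Parabolic averaging}

\begin{lemma}\label{avg}
On a bounded time interval, consider
\[
\partial_tw=\nu\Delta w+E_j(t)w+M_j(t)w+Q_j(t)(w,w).
\]
For $r=6,7$, assume that $\|E_j\|_{H^{r+1}\to H^{r-1}}\to0$ uniformly in $t$, and that $M_j:H^r\to H^{r-1}$ and $Q_j:H^r\times H^r\to H^{r-1}$ are uniformly bounded. Assume that, on trigonometric polynomials, $M_j$ and $Q_j$ converge to $M$ and $Q$ as distributions in $(t,x)$. Let $\mathcal B\subset\cH$ be a bounded closed convex set of data on which the solutions of the limit equation are uniformly bounded.

Then the solutions exist for large $j$. The solution maps and their first two derivatives converge uniformly on $\mathcal B$. The convergence holds in $H^5$ uniformly in time, and in $H^6$ uniformly away from $t=0$.

Suppose also that $u_j=K_j(t)w+a_j(t)$. Let $K_j:H^r\to H^{r+1}$, for $r=5,6$, and $a_j\in H^7$ be uniformly bounded and convergent in the same distributional sense. Then the flows of $u_j$, and their first derivatives in the data, converge in $C^3(\T^2)$, uniformly in time and on $\mathcal B$.
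\end{lemma}

\begin{proof}
For large $j$ and $r=6,7$,
\[
\frac{\mathrm d}{\mathrm dt}\|w\|_r^2+\nu\|w\|_{r+1}^2\le C(1+\|w\|_r^2)\|w\|_r^2 .
\]
The case $r=6$ gives bounds in $L^\infty H^6\cap L^2H^7$, on a time interval that depends only on the size of the data. The case $r=7$ then bounds $t\|w\|_7^2$, and the equation bounds $\partial_tw$ in $L^2H^5$.

Take any sequence of data in $\mathcal B$. Along a subsequence, the data converge weakly and the solutions converge in $C_tH^5\cap L^2_tH^6$. Approximate the limit by step functions in time whose values are trigonometric polynomials. This lets us pass to the limit in $M_j$ and $Q_j$. So the limit solves the limit equation, whose solutions are unique. Interpolation gives convergence in $H^6$ away from $t=0$.

The same argument applies to the constant sequence of equations, so the convergence is uniform on $\mathcal B$. It can be repeated finitely many times to cover the whole interval. The first and second variations, in bounded directions, solve linear equations of the same type and are treated in the same way.

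Finally, $u_j$ and its first variation are bounded in $L^\infty_tC^5$ and converge as distributions. Their time integrals therefore converge uniformly in $C^4$. In the integral equations for the flow and its variation, integrate by parts in time and apply Gr\"onwall's inequality. This gives convergence in $C^3$.
\end{proof}

\end{document}
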